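\documentclass[preprint, authoryear]{elsarticle}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newdefinition{alg}{Algorithm}[section]
\newproof{proof}{Proof}

\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Nearly Single Exponential Bounds for Separating Orbits of Tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two $n\times n\times n$ tensors over an algebraically closed field of characteristic zero. Whether they differ by a change of bases is a question about a polynomial system in $\Theta(n^2)$ unknowns, and elimination answers it with $2^{O(n^2)}$ operations. We show that $2^{n^{1+o(1)}}$ operations suffice for every pair of tensors. The same bound holds for equivalence of cubic forms and for isomorphism of associative and Lie algebras. The test is a straight line program with quasi-inverses, and on integer inputs it gives a randomized algorithm whose bit complexity has the same exponent.
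\end{abstract}

\maketitle
\tableofcontents

%----------------------------------------------------------------------------

\section{Introduction}
\subsection{Background}

Two tensors $v,w\in k^n\otimes k^n\otimes k^n$ are \emph{isomorphic} if
\[ w=(g_1\otimes g_2\otimes g_3)\cdot v\quad\text{for some } g_1,g_2,g_3\in GL_n(k).\]
Deciding isomorphism is polynomial time equivalent to deciding equivalence of cubic forms, or isomorphism of associative or Lie algebras \citep{GQ}. Over finite fields, the problem contains a principal hard case of group isomorphism. Over $\mathbb C$, it asks whether two tripartite quantum states have the same type of entanglement.

The group has dimension $\Theta(n^2)$, and a basic problem is to lower the resulting exponent from $n^2$ to about $n$. Over $\mathbb F_q$ there has been much progress. \citet{LQ} reached $q^{O(n)}$ for random spaces of alternating matrices. In the worst case, \citet{Sun} first improved on $q^{O(n^2)}$, and \citet{IMQSZ} obtained $q^{\widetilde O(n^{3/2})}$; see \citet{GIQS} for characteristic two. These algorithms enumerate vectors over the field.

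Over $\mathbb C$ there is no such enumeration. One can solve for the entries of the $g_i$ with $2^{O(n^2)}$ operations, and the same polynomial system puts the problem in AM under the generalized Riemann hypothesis \citep{Koiran}. Faster methods treat certain tensors with large Lie algebras of symmetries \citep{BMW}, and random tensors under orthogonal and unitary groups \citep{CEMQ}. To our knowledge, no bound of the form $2^{o(n^2)}$ has been proved for all complex tensors.

%----------------------------------------------------------------------------

\subsection{Separating Orbits with Few Parameters}

\citet{Kadish} separated all orbits of a fixed group, closed or not, with polynomially many operations. His idea is to trade the orbit problem for a linear system with varying coefficients, and to solve that system uniformly in the coefficients. The case distinctions are absorbed by the \emph{quasi-inverse}
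\[ \{u\}=\begin{cases}1/u & u\neq 0\\ 0 & u=0,\end{cases}\]
and the exponent of the cost depends only on the number of coordinates on the group. We use the quasi-inverse to write our test as a straight line program. For groups of growing dimension, the task is to show that $n^{1+o(1)}$ coordinates are enough, because linear algebra recovers the others.

Let $k$ be algebraically closed of characteristic zero, and let $G$ be a product of general linear groups. Let $E$ be a faithful $G$-module of dimension $n$ that is a direct sum of standard modules, their duals, and trivial lines. Put $V=E\otimes E\otimes E$. Throughout, $\mu(n)$ stands for a function of the form
\[ \mu(n)=2^{O(\sqrt{\log n\,\log\log n})}=n^{o(1)},\]
where the implied constant is absolute but may change between occurrences.

\begin{thm}\label{main}
There is an algorithm that writes a straight line program, using $0,1,+,-,\times$ and $\{\cdot\}$, for a function $\chi\colon V\times V\to\{0,1\}$ such that:
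\begin{enumerate}
\item $\chi(v,w)=1$ if and only if $G\cdot v=G\cdot w$.
\item The length of the program, and the time to write it, are at most $2^{n\mu(n)}$.
\item If $v,w$ have integer entries of at most $\beta$ bits, a randomized Turing machine computes $\chi(v,w)$ with bounded error in time $2^{n\mu(n)}\beta^{O(1)}$.
\end{enumerate}
\end{thm}

Thus the functions $\chi(\cdot,w)$ are invariants that separate all orbits, and a single program encodes them. For tensor isomorphism, take $G=GL_m^3$ and $n=3m$. For cubic forms in $m$ variables, take $G=GL_m$ and $E=(k^m)^*$. For $m$-dimensional algebras given by structure constants, take $E=k^m\oplus(k^m)^*$. Each of these problems therefore has complexity $2^{m^{1+o(1)}}$.

In more detail, view a tensor as a linear map $T\colon A\to\Hom(B,C)$, and call the matrices $T(x)$ its \emph{slices}. Our main structural result is an alternative. Either the images of a few generic vectors of $A$ determine every isomorphism on all of $A$, or one can compute a canonical proper subspace of $A$, $B$ or $C$. In the first case, the problem is linear once the images are given. In the second, we pass to the stabilizer of the subspace.

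Several ideas come from the finite setting. Guessing a few vectors is the individualization of \citet{LQ}. Extracting subspaces from slices of low rank is central to \citet{Sun} and \citet{IMQSZ}. Shrinking a coset along a filtration is the method of \citet{Luks82,Luks92}. The use of the Lie algebra of a stabilizer as a canonical structure follows \citet{BMW}. Over an infinite field, however, a guess is a variable. We must eliminate it before degrees grow, and we must control the field extensions that elimination creates.

The proof has three parts. Section 2 sets up the programs and solves the orbit problem for tensors of order two with parameters. Section 3 proves the alternative. Section 4 gives the algorithm, proves it correct, and bounds its cost.

%----------------------------------------------------------------------------

\section{Formulas for Linear Systems with Parameters}

\subsection{Straight Line Programs and Procedures}

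Let $\Omega$ be an algebraic closure of $k(t_1,t_2,\ldots)$. All varieties are taken over $\Omega$. By the Nullstellensatz, this does not change whether two points of $V$ over $k$ share an orbit.

A \emph{procedure} has its input in $k$. It performs discrete computations, field operations and zero tests in $\Omega$, and two further instructions:
\begin{enumerate}
\item It may draw an unused $t_i$. Choices made this way are \emph{generic}.
\item It may choose any root of a monic squarefree polynomial whose coefficients it has computed.
\end{enumerate}
The second instruction gives a procedure many \emph{runs}, and allows any finite choice. The \emph{weight} of a run is the product of the degrees of its polynomials. A procedure \emph{accepts} if some run accepts. At any moment, a point is \emph{old} if it is algebraic over $k$ and the $t_i$ already drawn. Old points are dense in every variety defined by the data computed so far.

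\begin{prop}\label{slp}
Suppose that, on inputs of a given size at most $s$, each run of a procedure has at most $s$ steps and weight at most $\Delta$. Then in time $(s\Delta)^{O(1)}$ one can write a straight line program with quasi-inverses whose value is $1$ on accepted inputs and $0$ on the others.
\end{prop}

\begin{proof}
The reciprocals of the weights sum to $1$, so there are at most $\Delta$ runs. We follow them together, as in the dynamic evaluation of \citet{DDD}. Let $F=k(t_1,t_2,\ldots)$. Keep a finite reduced $F$-algebra $R$, given by a multiplication table, whose homomorphisms to $\Omega$ are the partial runs being followed. To choose a root of $f$, replace $R$ by $R[z]/(f)$, which is again reduced. To test $u\in R$, solve the linear system $u^2y=u$. Then $e=uy=u\{u\}$ is idempotent, and we continue separately with the nonzero factors among $eR$ and $(1-e)R$. The algebras in use have total dimension at most $\Delta$, so this takes $(s\Delta)^{O(1)}$ operations and tests in $F$.

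Represent elements of $F$ by pairs of division-free programs in the input and the $t_i$. The Witness Theorem \citep[Chapter 7]{BCSS} decides whether such a program vanishes identically in the $t_i$ at a given input, using polynomially many operations and tests in $k$. We now have a deterministic machine over $k$. Unroll it into a circuit \citep{Poizat}. As in \citet{Kadish}, a test becomes the bit $e=u\{u\}$, and a branch becomes $ex+(1-e)y$.
\end{proof}

%----------------------------------------------------------------------------

\subsection{Kernels that Depend on Parameters}

Kadish's formulas for a kernel cover every pattern of pivots. With generic choices one pattern is enough, and the formula has small degree. Below, a vector of rational functions is given by programs for its numerators and a common denominator. It is \emph{defined} where that denominator is nonzero.

\begin{lem}\label{chart}
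Consider a linear system in $p$ unknowns whose coefficients are rational functions of $y$. Fix $d\le p$, and call $y$ \emph{good} if the system is defined at $y$ and its solutions form an affine space of dimension $d$. One can compute a rational vector $h(y)$, of polynomially bounded degree and length, such that:
\begin{enumerate}
\item At every good point where $h$ is defined, $h(y)$ is a solution.
\item At every old good point, $h$ is defined and $h(y)$ is a generic solution.
\end{enumerate}
\end{lem}

\begin{proof}
Take $p-d$ generic linear combinations of the equations, add $d$ generic affine equations, and apply Cramer's rule. Where the determinant is nonzero, the combinations cut out an affine space of dimension $d$. At a good point, this space is the solution space. An old point is independent of the generic choices, which gives the second claim.
\end{proof}

For the parameters themselves we use a theorem of \citet{Lecerf}. Consider $s$ equations and one inequation in $m$ variables, of degrees at most $D$, given by programs of length at most $s$. With generic choices, $(smD^m)^{O(1)}$ operations produce a squarefree polynomial of degree at most $D^m$ and a parametrization of the isolated solutions by its roots.

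It follows that a procedure of weight at most $(m+1)D^m$ can reach a generic point of each irreducible component of the solution set. Indeed, choose $d\le m$ and add $d$ generic affine equations. These meet every component of dimension $d$ in generic points, which are isolated solutions of the new system.

%----------------------------------------------------------------------------

\subsection{Tensors of Order Two}

Say that a procedure \emph{samples} a variety $Z$ if each run rejects or returns a point of $Z$, and each irreducible component of $Z$ contains a returned point. The square root in the next proof is a classical device; for its use in algorithms see \citet{BFP}.

\begin{prop}\label{two}
Let $\Gamma$ be a product of groups $GL(N_\alpha)$, $O(N_\alpha)$ and $Sp(N_\alpha)$, with $\sum\dim N_\alpha\le c$. Let $\bt$ be a tuple of tensors of order at most two on the $N_\alpha$ and their duals. Let $\bt'(y)$ be a tuple of the same shape, rational in $y\in\Omega^m$. Suppose that $c\geq 2$, and that $D$ bounds $c$, the length of the tuples, and the degrees and program lengths in $\bt'$. Then
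\[ Z=\{(y,\gamma)\in\Omega^m\times\Gamma \mid \bt'(y)\text{ is defined and }\gamma\cdot\bt=\bt'(y)\}\]
can be sampled with weight and number of steps $D^{O(m+c)}$.
\end{prop}

\begin{proof}
Give $\mathcal N=\Omega\oplus\bigoplus_\alpha(N_\alpha\oplus N_\alpha^*)$ its natural symmetric form. All our tensors lie in $\mathcal N\otimes\mathcal N=\End\mathcal N$. Append to both tuples the projections onto the summands, the forms defining $\Gamma$, and then the adjoints of all entries. Now $Z$ consists of the pairs $(y,g)$ with $g^*g=1$ and $g\bt=\bt'(y)g$, subject to $g=1$ on the line $\Omega$. Without the last condition, $g=\pm1$ on that line. So we may drop the condition and reject the wrong sign at the end.

Let $\mathcal C$ be the centralizer of $\bt$, and put $\mathcal H(y)=\{h\mid h\bt=\bt'(y)h\}$. If $h\in\mathcal H(y)$ is invertible, then $h^*h\in\mathcal C$. It has a square root $s\in\Omega[h^*h]$, and $hs^{-1}$ is an isometry in $\mathcal H(y)$. Hence the projection $Y$ of $Z$ is the set of $y$ for which $\mathcal H(y)$ contains an invertible element. On $Y$ we have $\dim\mathcal H(y)=\dim\mathcal C$.

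Apply Lemma \ref{chart} with $d=\dim\mathcal C$. The conditions that $h(y)$ be defined, invertible and in $\mathcal H(y)$ describe an open subset of $Y$. It contains the old points, so it is dense. We can therefore reach a generic point of each component of $Y$.

The map $Z\to Y$ is a base change of the flat orbit map $O(\mathcal N)\to O(\mathcal N)\cdot\bt$, so it is open. Thus a component $Z_1$ of $Z$ dominates a component of $Y$. Moreover, $Z_1$ is stable under the identity component of the stabilizer of $\bt$. So over the generic point $y$ it contains a whole component $F$ of the fiber.

Let $\mathcal C^+$ be the self-adjoint part of $\mathcal C$. The map $F\times\mathcal C^+\to\mathcal H(y)$, $(g,s)\mapsto gs$, has invertible differential at $(g,1)$, so it is dominant. A generic $h\in\mathcal H(y)$ therefore equals $gs$, where $g\in F$ and no two eigenvalues of $s$, equal or not, sum to zero. Such an $s$ is a polynomial in $s^2=h^*h$. We find it by choosing the eigenvalues of $h^*h$ and their square roots, and then using Hermite interpolation. This has weight $c^{O(c)}$, and we return $(y,hs^{-1})$.
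\end{proof}

%----------------------------------------------------------------------------

\section{Bounds for the Number of Slices}

We begin with two tools. The first is due to \citet{Flanders}.

\begin{lem}\label{flanders}
If $Z_0$ has maximal rank in a linear space of maps, then every $Z$ in the space sends the kernel of $Z_0$ into the image of $Z_0$.
\end{lem}

\begin{proof}
Put $Z_0$ in diagonal form, with rank $\rho$. In each minor of $Z_0+\varepsilon Z$ of size $\rho+1$, the coefficient of $\varepsilon$ vanishes.
\end{proof}

The second tool is a version of the destabilizing subobject of \citet{HN}. Let $\dim W=e$. A \emph{family} in $W$ is an irreducible variety of $d$-dimensional subspaces, given by a routine that returns generic members. For $U\subseteq W$, let $\varphi(U)=\dim(S\cap U)$, where the member $S$ is generic over $U$. Call the family \emph{even} if $\varphi(U)\le(d/e)\dim U$ for all $U$.

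\begin{lem}\label{even}
If a family is even and $d>0$, then any $j>(e/d)\ln e$ independent generic members span $W$. A family that is not even determines a proper nonzero subspace of $W$, equivariantly under $GL(W)$. With $e^{O(1)}$ generic members and operations, one can decide evenness and compute this subspace.
\end{lem}

\begin{proof}
In an even family, adding a generic member to $U$ multiplies the codimension of $U$ by at most $1-d/e$. This proves the first claim.

Put $\lambda=d/e+1/(2e^2)$ and $\theta(U)=\varphi(U)-\lambda\dim U$. We have
\[ \theta(U+U')+\theta(U\cap U')\geq\theta(U)+\theta(U'),\]
so the maximizers of $\theta$ are closed under sums. They have equal dimensions, since $j\lambda\notin\mathbb Z$ for $1\le j\le e$. Hence there is a unique maximizer $U_*$. It is zero exactly when the family is even, and it is proper because $\theta(W)<0$.

To compute it, draw $J=4e^5$ independent generic members $S_j$, and put
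\[ \theta_J(U)=\frac1J\sum_j\dim(S_j\cap U)-\lambda\dim U.\]
Any $U$ is defined over an extension of transcendence degree at most $e^2$ of the field of definition of the family. So at most $e^2$ of the $S_j$ fail to be generic over $U$, and $0\le\theta_J-\theta\le1/(4e^2)$. The values of $\theta$ lie in $\frac1{2e^2}\mathbb Z$, so $U_*$ is also the unique maximizer of $\theta_J$.

Let $\mathcal B$ be the space of maps $\bigoplus S_j\to W\otimes\Omega^{J\lambda}$ of the form $(s_j)\mapsto\sum s_j\otimes u_j$. For a subspace $P$ of the source, $\mathcal BP=U\otimes\Omega^{J\lambda}$, where $U$ is spanned by the components of $P$. Also $P\subseteq\bigoplus(S_j\cap U)$. Thus any $P$ that maximizes $\dim P-\dim\mathcal BP$ yields $U=U_*$. For any matrix space, such a $P$ can be computed with polynomially many field operations \citep{IQS}.
\end{proof}

Now let $T\colon A\to\Hom(B,C)$ be linear and nonzero, where $A,B,C$ have dimensions $a\le b\le c$. For $\xi=(x_1,\ldots,x_q)\in A^q$, define
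\[ \mathcal D(\xi)=\{(YT(x_j)-T(x_j)X)_{j=1}^q\mid X\in\End B,\ Y\in\End C\}.\]
These are the trivial first-order deformations of the tuple of slices. Write $\iota_i(Z)$ for the tuple with $Z$ in place $i$ and zeros elsewhere, and put
\[ A_0(\xi)=\{x\in A\mid\iota_i(T(x))\in\mathcal D(\xi)\text{ for all }i\}.\]
For a concatenation of tuples, $A_0(\xi,\xi')\subseteq A_0(\xi)\cap A_0(\xi')$.

\begin{prop}\label{alt}
With $c^{O(1)}$ steps and no choice of roots, one can compute either
\begin{enumerate}
\item a proper nonzero subspace of $A$, $B$ or $C$, or
\item an integer $q$ with $qa\le c\,\mu(c)$ such that $A_0(\xi)=0$ for generic $\xi\in A^q$.
\end{enumerate}
The output is equivariant under $GL(A)\times GL(B)\times GL(C)$.
\end{prop}

\begin{proof}
If $T(A)B\neq C$, output $T(A)B$. Otherwise we construct, in order, at most four families. Each is defined from $T$ without reference to bases. If one is not even, we output the subspace from Lemma \ref{even}, or its annihilator if it lies in $A^*$. So assume that all the families we meet are even. We show that the second outcome occurs. Set
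\begin{gather*}
z=\lceil\log_2c\rceil+1,\quad r=\lceil c/b\rceil,\quad \ell=\big\lceil\sqrt{z/\log_2(2z)}\,\big\rceil,\quad \eta=1/(32z^2),\\
M=32z^3+1,\quad M'=2Mz,\quad R=M(M'+1),\quad \kappa=R^{-\ell},\quad \delta=\kappa/(8z),\\
f=M\lceil(2c^2)^{1/\ell}\rceil+1,\qquad q_0=r(\ell f+M').
\end{gather*}
Then $c\le rb\le2c$, and $\ell,f,M',1/\delta$ are at most $\mu(c)$. Take $\xi\in A^{q_0}$ generic, and let $A_0=A_0(\xi)$.

If $A_0$ has codimension at least $\delta a$, consider the family of annihilators $A_0^\perp\subseteq A^*$. Then $\lceil z/\delta\rceil$ generic members span, and $q=q_0\lceil z/\delta\rceil$ has the required properties. It remains to derive a contradiction when the codimension is less than $\delta a$.

To balance dimensions, let $\widehat B=B^r$. For $\alpha\in A^r$, let $\widehat T(\alpha)\colon\widehat B\to C$ be the row of the $r$ corresponding slices. Choose independent generic $\alpha_1,\ldots,\alpha_M\in A_0^r$, and put $Z_j=\widehat T(\alpha_j)$.

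\emph{First, the common kernel of the $Z_j$ has dimension less than $\kappa c$.} Let $K_j$ be the common kernel of $Z_1,\ldots,Z_j$, with $K_0=\widehat B$. Since $2c(1-\eta)^{M-1}<1$, there is a least $m<M$ with $\dim K_{m+1}\geq(1-\eta)\dim K_m$. Write $\dim K_{m+1}=\nu c$, and suppose that $\nu\geq\kappa$.

The space $C'=Z_{m+1}K_m$ has dimension at most $2\eta\nu c$. Let $B'\subseteq B$ be spanned by the $r$ projections of $K_{m+1}$, so that $\dim B'\geq\nu b/2$. Lemma \ref{flanders}, applied to the restrictions of $\widehat T(A_0^r)$ to $K_m$, gives
\[ T(A_0)B'\subseteq C'.\]
Repeat the whole construction, including the choice of $\xi$, independently $J=\lceil2z/\nu\rceil\le4z/\nu$ times. The family of the $B'$ is even, so the $J$ copies of $B'$ span $B$. The intersection $A_1$ of the $J$ copies of $A_0$ has codimension at most $J\delta a\le a/2$, and
\[ \dim T(A_1)B\le J\cdot2\eta\nu c\le8z\eta c.\]
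The family of the $A_1$ is even, so $2z$ of them span $A$. Hence $\dim T(A)B\le16z^2\eta c=c/2$, which is false. This proves the claim.

It follows that some $Z_j$ has rank at least $c/(2M)$, and so does $\widehat T(\alpha)$ for generic $\alpha\in A^r$. The images of these maps form our last family. It is even, so $M'$ generic images span $C$.

\emph{Next, we produce a polynomial identity.} Divide $\xi$ into blocks of $r$ vectors. They give maps $\widehat T_{p,i}$, for $1\le p\le\ell$ and $1\le i\le f$, and $M'$ \emph{spare} maps whose images span $C$. For $P=(P_B,P_C)\in\End B\times\End C$, let $\widehat P$ be the diagonal action of $P_B$ on $\widehat B$. Each block $\widehat T$ defines an operator $\partial P=P_C\widehat T-\widehat T\widehat P$, and
\[ \partial(PQ)=\partial(P)\,\widehat Q+P_C\,\partial(Q).\]
Since $\alpha_j\in A_0^r$, there is an element $X_{p,i,j}$ with $\partial_{p,i}X_{p,i,j}=Z_j$ that is killed by the operators of all other blocks. Since $f^\ell>2c^2M^\ell$, there are scalars $\varepsilon(i_1,\ldots,i_\ell)$, not all zero, such that
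\[ \sum_{i_1,\ldots,i_\ell}\varepsilon(i_1,\ldots,i_\ell)\,X_{1,i_1,j_1}\cdots X_{\ell,i_\ell,j_\ell}=0\quad\text{for all }j_1,\ldots,j_\ell.\]

\emph{Finally, we differentiate the identity.} Fix indices with $\varepsilon(i_1^\circ,\ldots,i_\ell^\circ)\neq0$. Let $\mathcal P_p$ be the set of elements
\[ \sum_{i_{p+1},\ldots,i_\ell}\varepsilon(i_1^\circ,\ldots,i_p^\circ,i_{p+1},\ldots,i_\ell)\,X_{p+1,i_{p+1},j_{p+1}}\cdots X_{\ell,i_\ell,j_\ell},\]
as the $j$'s vary. Let $\rho_p$ be the largest rank of $\widehat P$ for $P\in\mathcal P_p$. Then $\rho_0=0$. Also $\rho_\ell\geq c$, because $\mathcal P_\ell$ consists of a nonzero scalar.

Given $Q\in\mathcal P_p$ and $j\le M$, the product rule gives $P\in\mathcal P_{p-1}$ with $\partial_{p,i_p^\circ}P=Z_j\widehat Q$. This $P$ commutes with the spare maps, so $\rk P_C\le M'\rho_{p-1}$. Thus $\rk(Z_j\widehat Q)\le(M'+1)\rho_{p-1}$ for every $j$. The bound on the common kernel of the $Z_j$ now gives
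\[ \rho_p\le\kappa c+R\rho_{p-1}.\]
Therefore $\rho_\ell<\kappa cR^\ell=c$, a contradiction.
\end{proof}

An \emph{isomorphism} from $T$ to $T'$ is a triple of invertible maps with $T'(g_Ax)=g_CT(x)g_B^{-1}$ for all $x$. In the second outcome, $g_A$ has only $qa$ degrees of freedom.

\begin{lem}\label{recover}
Let $\xi\in A^q$ be generic, with $A_0(\xi)=0$. Given $T'$, one can compute a rational map $g\colon A^q\to\End A$, of degree and length $(qc)^{O(1)}$, such that $g(g_A\xi)=g_A$ for every old isomorphism from $T$ to $T'$.
\end{lem}

\begin{proof}
Suppose $u=(u_B,u_C)$ is invertible and $u_CT(x_j)=T(x_j)u_B$ for all $j$. The map whose image is $\mathcal D(\xi)$ depends linearly on $\xi$, and has $u$ in its kernel. By Lemma \ref{flanders}, $\iota_i(u_CT(x)-T(x)u_B)\in\mathcal D(\xi)$ for all $i$ and $x$. Right multiplication by $u_B^{-1}$ preserves $\mathcal D(\xi)$, so
\begin{equation}\label{inv}
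\iota_i\big(u_CT(x)u_B^{-1}-T(x)\big)\in\mathcal D(\xi).
\end{equation}

For a variable tuple $\xi'=(x_j')$, use Lemma \ref{chart} to solve $h_CT(x_j)=T'(x_j')h_B$. Take for $d$ the dimension of the solution space when $(T',\xi')=(T,\xi)$. At $\xi'=g_A\xi$ the resulting $h$ is defined and invertible. For $x\in A$, consider the linear conditions on $x'\in A$ given by
\[ \iota_i\big(h_C^{-1}T'(x')h_B-T(x)\big)\in\mathcal D(\xi)\quad\text{for all }i.\]
Apply (\ref{inv}) with $u=(h_B^{-1}g_B,h_C^{-1}g_C)$. The conditions then say that $g_A^{-1}x'-x\in A_0(\xi)$. So their only solution is $x'=g_Ax$, and a second use of Lemma \ref{chart} gives $g$.
\end{proof}

%----------------------------------------------------------------------------

\section{Separating Orbits}

The algorithm keeps a connected group $H\subseteq G$ and shrinks it until it fixes $v$. Write $H=U\ltimes L$, with $U$ unipotent and $L$ reductive. We store the Lie algebras $\fh$ and $\fu$, and a \emph{splitting} of $L$. The latter consists of a basis of $E$ that diagonalizes a maximal torus, the lattice $\Lambda\subseteq\mathbb Z^n$ of relations among the weights of $E$, and Chevalley generators for the simple factors $S_i$ of $L$. Linear algebra then decomposes $E$ into irreducible $L$-modules, which we call \emph{blocks}. Put $\fs=\bigoplus\fs_i$, where $\fs_i$ is the Lie algebra of $S_i$.

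\subsection{Reducing a Reductive Group}

We use one fact from the classification of small representations \citep{AVE}. If a simple group $S$ has a nontrivial irreducible module of dimension less than $\frac1{10}\dim S$, then $S$ is classical and the module is its natural module or the dual.

\begin{lem}\label{lift}
Let $S$ be a simple factor of $L$. One can compute a surjective polynomial map $\Omega^{2\dim S}\to S$ of degree and length $n^{O(1)}$. Given an automorphism $\psi$ of its Lie algebra, one can sample $\{s\in S\mid\Ad s=\psi\}$ with weight $n^{O(1)}$.
\end{lem}

\begin{proof}
Multiply root subgroups one at a time, each chosen to raise the generic rank of the Jacobian. After $\dim S$ factors the product is dense, so its square is $S$.

Multiplying $\psi$ by $\Ad$ of a generic element, we may assume that $\psi$ lies in the big cell if it is inner. Order a Chevalley basis by height and compute the $LDU$ factorization of $\psi$. If $\psi$ is inner, logarithms lift the two unipotent factors. It remains to find the torus elements with given values on the simple roots. By the Smith form of the Cartan matrix, this requires roots whose degrees have product equal to its determinant, which is at most $n$. Check the result, and reject on any failure.
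\end{proof}

\begin{lem}\label{cases}
Let $\fk\subsetneq\fs$ be a subalgebra, with projections $\fk_i\subseteq\fs_i$. One of the following holds.
\begin{enumerate}
\item[(a)] The projection of $\fk$ to some $\fs_i\oplus\fs_j$ is the graph of an isomorphism.
\item[(b)] Some $\fs_i$ is classical with natural module $N$, where $\dim N\geq100$, and $N$ is a reducible $\fk_i$-module with a composition factor of dimension greater than $\frac12\dim N$.
\item[(c)] The sum $\fs'$ of the $\fs_i$ with $\fk_i\neq\fs_i$ is nonzero, and $\fs=\fk+\fs'$. For these $i$, every simple subalgebra of $\fk_i$ has dimension at most $(1-10^{-4})\dim\fs_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose (a) and (b) fail. By Goursat's lemma, $\fk$ maps onto the sum of the $\fs_i$ with $\fk_i=\fs_i$. Thus $\fs=\fk+\fs'$ and $\fs'\neq0$.

The dimension bound is immediate if $\dim\fs_i\le10^4$. Otherwise $\fs_i$ is classical, with $\nu=\dim N\geq100$. Let $\mathfrak m\subseteq\fk_i$ be a simple Levi factor. If its composition factors on $N$ have dimension at most $\nu/2$, then $\dim\mathfrak m\le\nu^2/4$. If not, then $\fk_i$ is irreducible on $N$, and by the tensor decomposition of $N$ so is $\mathfrak m$. Then either $\dim\mathfrak m\le10\nu$, or $\mathfrak m$ is $\mathfrak{so}(N)$ or $\mathfrak{sp}(N)$ inside $\mathfrak{sl}(N)$. The bound holds in every case.
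\end{proof}

In case (b), $\fk_i$ determines a proper nonzero subspace $Q\subset N$. Take the socle if it is proper, and otherwise the unique irreducible summand of dimension greater than $\frac12\dim N$. If $N$ carries a form, adjust $Q$ as follows. Replace a degenerate $Q$ by $Q\cap Q^\perp$, and replace a nondegenerate $Q$ by $Q^\perp$ if that is smaller.

%----------------------------------------------------------------------------

\subsection{The Orbit Separating Algorithm}

The algorithm applies the same constructions to $v$ and $w$. A run rejects whenever the construction for $w$ fails, or yields a different case or a different kind of object.

\begin{alg}\label{algo}
Start with $H=G$.
\begin{enumerate}
\item If $\fh v=0$, accept if $v=w$ and reject otherwise.
\item Put $V_0=V$ and $V_{j+1}=\fu V_j$. Take the largest $i$ with $\fh v\subseteq V_i$, and reject if $w-v\notin V_i$. Choose $L$-stable decompositions $V_j=V^j\oplus V_{j+1}$, and let $\pi\colon V\to V^i$ be the projection.
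\item If $W=\pi(\fu v)$ is nonzero, choose an $L$-stable complement to $W$ in $V^i$. Move $v$ and $w$ by elements of $U$ so that $\pi v$ and $\pi w$ lie in this complement. Replace $\fu$ by $\{X\in\fu\mid\pi(Xv)=0\}$, and go to (1).
\item If $\fs\,\pi v=0$, choose a linear form on $V^i$ that transforms by a nontrivial character of $L$ and is nonzero at $\pi v$. Let $\sigma_v,\sigma_w$ be its values at $\pi v,\pi w$, and go to (7).
\item Choose three blocks such that the component $T$ of $\pi v$ in their tensor product is not killed by $\fs$. Let $T'$ be the same component of $\pi w$. After reordering and dualizing, call the blocks $A,B,C$, and apply Proposition \ref{alt}. Let $\sigma_v$ be the subspace in the first outcome, and the line $\Omega T$ in the second. Define $\sigma_w$ from $T'$.
\item Apply Lemma \ref{cases} to the stabilizer $\fk\subsetneq\fs$ of $\sigma_v$, taking the first case that holds. In case (a), replace $\sigma_v$ by the graph. In case (b), replace it by $Q$. In case (c), keep it. Do the same for $\sigma_w$, with the same factors.
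\item Sample $s$ from the transporter $\mathcal X=\{s\in L\mid s\sigma_v=\sigma_w\}$.
\item Let $K$ be the stabilizer of $\sigma_v$ in $L$. Replace $w$ by $s^{-1}w$ and $H$ by $U\ltimes K^0$, and go to (1).
\end{enumerate}
\end{alg}

\begin{prop}\label{correct}
Each run has at most $n^2$ rounds. Some run accepts if and only if the inputs lie in the same $G$-orbit.
\end{prop}

\begin{proof}
Every round lowers $\dim H$. The points move only within their $G$-orbits, so acceptance is never mistaken. Conversely, suppose that $w\in H\cdot v$. We show that this persists through the round on some run.

The affine space $v+V_i$ is $H$-stable, so it contains $w$. Since $U$ acts trivially on $V_i/V_{i+1}$, every $x\in v+V_i$ satisfies
\[ \pi(ulx)=l\pi(x)+\tau(u)\qquad(u\in U,\ l\in L).\]
Here $\tau\colon U\to V^i$ is the $L$-equivariant homomorphism with $\tau(\exp X)=\pi(Xv)$. Its image is $W$. So the moves in step (3) are found by linear algebra, and afterwards $ulv=w$ forces $\tau(u)=0$.

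If $W=0$, then $ulv=w$ gives $l\pi v=\pi w$. Steps (4)--(6) are $L$-equivariant, so $l\in\mathcal X$. Some run picks $s$ in the component $lK^0$, and then $s^{-1}ul\in U\ltimes K^0$.
\end{proof}

It remains to carry out steps (7) and (8). Call a round \emph{toral} if it comes from step (4), and otherwise name it by its case in step (6). We first bound the lattices.

\begin{lem}\label{lattice}
The covolume of $\Lambda$ never exceeds $6^n$. The toral rounds of a run can be performed with total weight at most $6^n$.
\end{lem}

\begin{proof}
Choose a maximal torus $\mathbb T'$ of $K^0$ inside a maximal torus $\mathbb T$ of $L$. Then $\mathbb T'=(\mathbb T\cap K)^0$. By reduced row echelon form, the stabilizer of a subspace in $\mathbb T$ is cut out by differences of two weights of the ambient module. In every case of the algorithm, therefore, $\mathbb T\cap K$ is cut out by signed sums of at most six weights of $E$. So $\Lambda$ is enlarged by vectors of length at most $6$ and then saturated. Its covolume grows by a factor of at most $6$ for each unit of rank. The initial lattice is also generated by such vectors.

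In a toral round, write the character as $\omega^d$ with $\omega$ primitive. Choose a cocharacter $\lambda$ with $\langle\omega,\lambda\rangle=1$. The elements $\lambda(z)$ with $z^d=\sigma_w/\sigma_v$ sample $\mathcal X$, with weight $d$. Here saturation divides the covolume by $d$. An integral lattice has covolume at least $1$, so the product of these $d$ is at most $6^n$.
\end{proof}

For a round of type (b), let $m=\min(\dim Q,\dim N-\dim Q)$. For a round of type (c), let $S'$ be the product of the factors in $\fs'$. The \emph{legs} of the round are $A,B,C$ if $\sigma_v=\Omega T$, and otherwise just the space containing $\sigma_v$. Let $c'$ be the largest dimension of a leg on which $S'$ acts nontrivially.

\begin{prop}\label{round}
Steps (7) and (8) can be performed with at most $2^{n\mu(n)}$ operations on each run. Their weight is $n^{O(1)}$ in type (a), $2^{O(m)}n^{O(1)}$ in type (b), and $2^{c'\mu(n)}$ in type (c).
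\end{prop}

\begin{proof}
\emph{Type (a).} Let $\psi_v,\psi_w\colon\fs_i\to\fs_j$ be the two isomorphisms. Every component of $\mathcal X$ contains some $s\in S_j$ with $\Ad s=\psi_w\psi_v^{-1}$. Apply Lemma \ref{lift}. The new diagonal factor inherits Chevalley generators from $\fs_i$.

\emph{Type (b).} We first carry one subspace to the other by a matrix on $N$. For $SL(N)$ this is linear algebra. In the presence of a form, choose an isometry between the subspaces and extend it by Witt's theorem. Only a nondegenerate orthogonal subspace requires roots, namely $m$ square roots to match orthogonal bases.

In the orthogonal case, correct the determinant with a reflection that preserves $Q$. If there is no such reflection, then $Q$ is isotropic of half the dimension, and the wrong determinant means that $\mathcal X$ is empty. The stabilizer of $Q$ in $SL(N)$, $Sp(N)$ or $SO(N)$ is connected, except in the nondegenerate orthogonal case. There a product of two reflections gives the second component. Lift the resulting matrices to $S_i$ in all ways by Lemma \ref{lift}. The same method carries a standard subspace to $Q$, and so transports a splitting to the new group.

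\emph{Type (c).} Since $L=S'K^0$, it suffices to sample $\mathcal X\cap S'$. Every factor of $S'$ acts nontrivially on a leg, so there are at most $3\log_2c'$ factors. Call a factor \emph{large} if its dimension exceeds $10c'$. Lemma \ref{lift} parametrizes the product of the other factors by a map $p(y_0)$ in $O(c'\log c')$ variables.

Each large factor is classical. Let $\Gamma$ be the product of the corresponding groups $GL(N)$, $O(N)$ and $Sp(N)$. At most one large factor acts on any leg, and it acts on a sum of copies of $N$ or of $N^*$. Hence, for $\Gamma$, a tensor on at most two legs is a tuple of tensors of order at most two. We now express the condition $\gamma p(y_0)\sigma_v=\sigma_w$ in the form required by Proposition \ref{two}.
\begin{enumerate}
\item Suppose that $\sigma_v$ is a $d$-dimensional subspace of a leg. Choose basis matrices $\beta,\beta'$ for $\sigma_v,\sigma_w$, and add to $\Gamma$ a factor $GL_d$ acting on the columns. The equation is $\gamma\beta=p(y_0)^{-1}\beta'$.
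\item Suppose that $\sigma_v=\Omega T$ and that $S'$ acts trivially on $C$. Then $T$ is already a tuple of matrices. With one more parameter $\zeta$, the equation is $\gamma T=\zeta\,p(y_0)^{-1}T'$.
\item Otherwise $\sigma_v=\Omega T$ and $c'=\dim C$. Take $g$ from Lemma \ref{recover}, and add parameters $\zeta$ and $\xi'\in A^q$. For $x$ in a basis of $A$, the equations are
\[ \gamma x=\zeta^{-1}p(y_0)^{-1}g(\xi')x,\qquad \gamma\cdot T(x)=p(y_0)^{-1}\cdot T'(g(\xi')x).\]
\end{enumerate}
In the third case, a solution gives $sT=\zeta T'$ for $s=\gamma p(y_0)$. Conversely, if $sT=\zeta T'$, then $(\zeta s_A,s_B,s_C)$ is an isomorphism from $T$ to $T'$. So every old $s$ gives a solution, with $\xi'=\zeta s_A\xi$.

There are at most $c'\mu(n)$ parameters, and the degrees are $n^{O(1)}$. Sample the solutions by Proposition \ref{two}. Reject if an orthogonal factor has determinant $-1$; this discards whole components. The remaining solutions map to the transporter taken modulo the centers of the large factors, and the image contains all its old points. Thus we reach each of its components. The centers fix $\sigma_v$, so lifting in all ways by Lemma \ref{lift} samples $\mathcal X\cap S'$.

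Finally, we split the new group. Its unipotent radical and a reductive complement are computed from the Lie algebra by linear algebra and Jordan decomposition, without roots \citep{deGraaf}. The complement is generated by the old center, a copy of $\fs/\fs'$, and a reductive part of $\fk\cap\fs'$. The copy of $\fs/\fs'$ inherits Chevalley generators, and its coroots have integer eigenvalues between $-n$ and $n$.

Take a generic element $X$ of a Cartan subalgebra of the last part. Choose its eigenvalues on the legs moved by $S'$, with weight at most $(3c')!$. Now $X$ lies in a Cartan subalgebra of $\fs'$. The simple roots of $\fs'$ take values at $X$ that are differences of the chosen eigenvalues. Each weight of $E$ is a combination of these roots with rational coefficients of height $n^{O(1)}$. So we find all eigenvalues of $X$ on $E$ by testing $n^{O(n)}$ candidates, with no further roots.

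This diagonalizes the new torus. By Lemma \ref{lattice}, the echelon form of its Lie algebra has rational entries of height at most $6^n$, which we recognize by search. We thus obtain $\Lambda$, and then the root spaces by linear algebra.
\end{proof}

%----------------------------------------------------------------------------

\subsection{Complexity Bounds}

The running times of the rounds add, but their weights multiply. We show that an expensive round makes a correspondingly large change in $L$. Write each block as $E_\alpha=\bigotimes_iE_{\alpha i}$, where $E_{\alpha i}$ is irreducible for $\fs_i$. Define
\[ \Psi(E_\alpha)=\sum_i\log_2(\dim E_{\alpha i})\,\ln(\dim\fs_i),\qquad \Phi=\sum_\alpha\dim(E_\alpha)\,\Psi(E_\alpha).\]
Then $0\le\Phi\le2n\log_2n\,\ln n$.

\begin{lem}\label{potential}
Let $0\le\varepsilon_i\le1$. Suppose that, for each $i$, every simple subalgebra in the projection of the Lie algebra of $K$ to $\fs_i$ has dimension at most $\exp(-\varepsilon_i)\dim\fs_i$. Then the round lowers $\Phi$ by at least
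\[ \sum_{\alpha,i}\varepsilon_i\dim(E_\alpha)\log_2(\dim E_{\alpha i}).\]
\end{lem}

\begin{proof}
Let $\mathfrak m_j$ be the new simple factors. A new block $E'$ in $E_\alpha$ occurs in a product $\bigotimes_iE_i'$, where $E_i'=\bigotimes_jE_{ij}'$ is a constituent of $E_{\alpha i}$ under $\bigoplus\mathfrak m_j$. The $j$th tensor factor of $E'$ has dimension at most $\prod_i\dim E_{ij}'$. If $E_{ij}'$ is nontrivial, then $\mathfrak m_j$ embeds in $\fs_i$. Hence
\[ \Psi(E')\le\sum_{i,j}\log_2(\dim E_{ij}')\,(\ln\dim\fs_i-\varepsilon_i)\le\Psi(E_\alpha)-\sum_i\varepsilon_i\log_2(\dim E_{\alpha i}).\]
Multiply by $\dim E'$ and sum over the new blocks.
\end{proof}

In particular, $\Phi$ never increases. We can now bound the weight of an arbitrary run. Step (3) uses no roots, and the toral rounds contribute at most $6^n$. A round of type (a) lowers the rank of $L$, so these rounds contribute $n^{O(n)}$ in all.

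In type (b), the simple factors of the stabilizer of $Q$ are classical groups, with natural modules of dimension at most $\dim N-m$. The dimension formulas show that each has dimension at most $(1-m/(2\dim N))\dim\fs_i$. Some block on which $\fs_i$ acts has dimension at least $\dim N$, so $\Phi$ falls by at least $m/2$. In type (c), Lemmas \ref{cases} and \ref{potential} show that $\Phi$ falls by at least $10^{-4}c'$.

By Proposition \ref{round}, in both types the logarithm of the weight is at most $\mu(n)$ times the fall in $\Phi$. So every run has weight at most
\[ 6^n\cdot n^{O(n)}\cdot2^{O(n\log^2n)\,\mu(n)},\]
which is again of the form $2^{n\mu(n)}$. The same bound holds for the number of steps. Propositions \ref{slp} and \ref{correct} now give the first two parts of Theorem \ref{main}.

For the third part, let $s$ be the length of the program. On integer inputs, every intermediate value is a fraction with $2^{O(s)}\beta$ bits. Hence at most $2^{O(s)}\beta$ primes divide a nonzero numerator or denominator that occurs. Modulo any other prime, the program has the same output. A random prime with $O(s+\log\beta)$ bits is such a prime with high probability, and evaluation modulo it takes time $(s\beta)^{O(1)}$. This completes the proof of the theorem.

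%----------------------------------------------------------------------------

\section{Conclusion}

In characteristic zero, the orbit problem for tensors of order three can be solved with an exponent nearly linear in the dimension of the underlying spaces. The bound needs no assumption on genericity, on the stabilizer, or on closedness of the orbit. It follows from linear algebra with parameters, once one knows that a tensor is either determined on one factor by a few slices or has a computable canonical subspace.

Our argument does not reach $2^{O(n)}$; the main loss is the factor $\mu$ in Proposition \ref{alt}. It also leaves open the case of small positive characteristic, and whether a finite list of separating invariants can be computed within the same bound.

%----------------------------------------------------------------------------

\end{document}
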